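\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assum}[theo]{Assumption}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\db}[1]{\boldsymbol{#1}}
\newcommand{\hb}{\mathbin{\widehat{\boxtimes}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{\bf The necessity of $C_1$-cofiniteness in logarithmic tensor product theory}
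\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huang, Lepowsky and Zhang constructed braided tensor categories of modules
for a vertex operator algebra under certain analytic hypotheses, for which
$C_1$-cofiniteness is known to be sufficient. We prove a converse. Let $V$
be a simple, self-contragredient, strongly finitely generated vertex operator
algebra of CFT type, and consider a category of grading-restricted generalized
$V$-modules containing $V$ and closed under finite direct sums, quotients and
contragredients. Then this category has the Huang--Lepowsky--Zhang structure,
with moderate growth, if and only if it is a tensor subcategory of the
category of $C_1$-cofinite modules. We assume neither semisimplicity nor
unitarity, and there may be infinitely many irreducible modules. The proof
compares two estimates for a space of correlation functions in many variables,
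using a limit theorem of Szeg\H{o} type.
\end{abstract}

\tableofcontents

\section{Introduction}

The main theorem of \cite{HLZ} constructs braided tensor category structure on
a category $\cC$ of generalized modules for a vertex operator algebra $V$. Its
principal hypotheses are analytic. Products of logarithmic intertwining
operators have to converge, to continue analytically, and to be expressible as
iterates. In this paper we determine, for strongly finitely generated $V$ and
under a growth condition on tensor powers, exactly which categories carry this
structure. The answer is purely algebraic.

\subsection{Sufficient conditions}

A generalized module $W$ is \emph{$C_1$-cofinite} if the span $C_1(W)$ of the
vectors $v_{-1}w$, with $\wt v>0$ and $w\in W$, has finite codimension. This
condition goes back to Nahm \cite{N}. Huang derived differential equations
from it \cite{H2}, and these are used in \cite[Section 11]{HLZ} to verify the
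analytic hypotheses. The theory was then applied to $C_2$-cofinite algebras
\cite{H3}, to the Virasoro algebra \cite{CJORY} and to many other examples.
Miyamoto proved that fusion preserves $C_1$-cofiniteness \cite{Mi}. Finally,
Huang \cite{H4} showed that the category $\cC_1(V)$ of $C_1$-cofinite
grading-restricted generalized modules is braided monoidal for every $V$.
Rigidity has been established in wide generality by Etingof and Penneys
\cite{EP} and by McRae \cite{Mc}.

These results leave open whether the theory of \cite{HLZ} reaches any
grading-restricted modules outside $\cC_1(V)$. The question has arisen even
for rational $V$. Liu \cite{L} proved that a strongly finitely generated
rational algebra of CFT type is $C_2$-cofinite provided that its irreducible
modules are $C_1$-cofinite. Dong, Ren, Xu and Zhu \cite{DRXZ} used positivity
to obtain $C_2$-cofiniteness for simple unitary algebras with
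finite-dimensional Zhu algebra.

\subsection{The converse}

We call $\cC$ an \emph{HLZ category} if it has the structure produced by the
main theorem of \cite{HLZ}; see Definition \ref{hlz}. It has \emph{moderate
growth} if for each object $Y$ there is a constant $C$ with
$\dim\End(Y^{\boxtimes n})\le C^n$ for all $n\ge1$.

\begin{theo}\label{main}
Let $V$ be a simple, self-contragredient, strongly finitely generated vertex
operator algebra of CFT type. Let $\cC$ be a full subcategory of the category
of grading-restricted generalized $V$-modules, containing $V$ and closed under
finite direct sums, quotients and contragredients. The following are
equivalent:
\begin{enumerate}
\item[(i)] $\cC$ is an HLZ category of moderate growth.
\item[(ii)] Every object of $\cC$ is $C_1$-cofinite, and $\cC$ is closed under
the tensor product of $\cC_1(V)$.
\end{enumerate}
In this case the inclusion $\cC\subset\cC_1(V)$ is a braided monoidal functor.
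If $\cC$ is rigid, then (i) implies (ii) without the assumption that $V$ is
self-contragredient.
\end{theo}

Thus, in this setting, the analytic hypotheses of \cite{HLZ} can hold only
where Huang's differential equations are available. For instance, over a
simple Virasoro vertex operator algebra no irreducible Verma module lies in an
HLZ category of moderate growth.

\begin{corol}\label{finite}
Let $V$ and $\cC$ be as in the first two sentences of Theorem \ref{main}. If
the objects of $\cC$ have finite length and there are finitely many
irreducible ones, then $\cC$ is an HLZ category if and only if (ii) holds. If
$V$ is rational, then its category of modules is an HLZ category if and only
if $V$ is $C_2$-cofinite.
\end{corol}

Nahm \cite{N} suggested that $C_1$-cofiniteness should correspond to
finiteness of the quantum dimension, and Theorem \ref{main} is in this spirit.
Note that the tensor products in (i) are universal only within $\cC$. Nothing
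is assumed about intertwining operators into other modules, or about the full
spaces of conformal blocks. Moderate growth is a consequence of (ii), but we
do not know whether it also follows from the remaining part of (i).

\subsection{The simple current case and the general case}

The idea is most easily seen when $W$ is a simple current. Suppose that $V$ is
strongly generated in weights at most $d$ and that $W$ is not $C_1$-cofinite.
After passing to $V\otimes V$, one finds vectors $\theta\in W'$ of arbitrarily
large level $N$ on which the intertwining operators of $W$ vanish to order at
least $N/d$. These operators commute up to a scalar function, so those of
$W^{\boxtimes n}$ vanish on $\theta$ to order about $nN/d$. But strong finite
generation bounds this order by $dN+O(1)$ for each $n$. For $n>d^2$ we have a
contradiction.

In general the vanishing takes place only in the vacuum channel of
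$W\boxtimes W'$, and braiding mixes this channel with the others, so that
orders of vanishing can no longer be added. We therefore count dimensions. The
vectors $\theta$ give many $n$-point functions whose vacuum channel vanishes to
high order in every variable. On the unit torus these vanishing conditions
form a Toeplitz system. It follows that the common kernel of the contractions
with $W'$ occupies at least a fraction $e^{-O(\sqrt n)}$ of the $n$-fold tensor
product. Rigidity and moderate growth make the same fraction exponentially
small.

Section 2 fixes the setting. Section 3 contains the two estimates for orders
of vanishing. In Section 4 we convert products of intertwining operators into
Laurent polynomials. The upper and lower bounds for the common kernel are
proved in Sections 5 and 6, and in Section 7 we deduce the results above.

\section{The setting}

We use the terminology of \cite{HLZ}. In particular
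$Y(v,x)=\sum v_nx^{-n-1}$, and $W'$ is the contragredient of $W$. By a
\emph{module} we mean a grading-restricted generalized module, and
intertwining operators may be logarithmic. The \emph{level} of a homogeneous
vector in an irreducible module is its weight minus the lowest weight. The
length of an object $Y$ is denoted by $\ell(Y)$.

\begin{assum}\label{assum}
The vertex operator algebra $V=\coprod_{n\ge0}V_{(n)}$ is simple and
$V_{(0)}=\C\mathbf 1$. There is an integer $d\ge2$ such that $V$ is spanned by
the vectors $a^1_{-n_1}\cdots a^k_{-n_k}\mathbf 1$ with $n_i\ge1$ and
$1\le\wt a^i\le d$. We call the homogeneous vectors of these weights
\emph{generators}. The category $\cC$ is a full subcategory of the category of
$V$-modules, containing $V$ and closed under finite direct sums, quotients and
contragredients.
\end{assum}

Such a category is also closed under submodules, and so it is abelian.

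\begin{defi}\label{hlz}
We call $\cC$ an \emph{HLZ category} if the following conditions hold.
\begin{enumerate}
\item[(a)] For $X,Y$ in $\cC$ there are an object $X\boxtimes Y$ and an
intertwining operator $\Y$ of type $\binom{X\boxtimes Y}{X\;Y}$ which is
universal among those with target in $\cC$.
\item[(b)] Products of two intertwining operators among objects of $\cC$
converge absolutely for $|x_1|>|x_2|>0$ and extend to multivalued analytic
functions on $x_1x_2(x_1-x_2)\ne0$. Iterates converge absolutely for
$|x_2|>|x_1-x_2|>0$.
\item[(c)] $(\cC,\boxtimes,V)$ is a braided monoidal category. Its unit
isomorphisms are induced by the module vertex operators, and its braiding and
associativity isomorphisms satisfy
\begin{align}
\mathcal R\,\Y(w_1,x)w_2&=e^{xL(-1)}\Y(w_2,e^{\pi i}x)w_1,\label{R}\\
\mathcal A\,\Y(w_1,x_1)\Y(w_2,x_2)w_3&=\Y(\Y(w_1,x_1-x_2)w_2,x_2)w_3,\label{A}
\end{align}
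the latter for real $x_1>x_2>x_1-x_2>0$.
\end{enumerate}
\end{defi}

\begin{rema}
By the main theorem of \cite{HLZ} (Subsection 12.4 there), Assumptions 10.1
and 12.1 of that work imply (a)--(c). The analytic continuation in (b) is the
case of Assumption 12.1 in which one of the three operators is
$Y(\mathbf 1,x)$. We do not assume that the weights are real, or that products
of more than two operators converge.
\end{rema}

The next two results will be needed only in Section 7.

\begin{theo}[\cite{H4}]\label{huang}
The category $\cC_1(V)$ satisfies (a)--(c). Its tensor product, which we
denote by $\hb$, satisfies Nahm's inequality \textup{(\cite{N}; see also
\cite{Mi})}
\[
\dim\,(X\hb Y)/C_1(X\hb Y)\le\dim X/C_1(X)\cdot\dim Y/C_1(Y).
\]
\end{theo}

\begin{theo}[\cite{Mc}]\label{mcrae}
Let $V\cong V'$, and let $Y$ be an object of an HLZ category. If for some $n$
one of the spaces $\End(Y^{\boxtimes n})$ and
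$\Hom((Y')^{\boxtimes n}\boxtimes Y^{\boxtimes n},V)$ has dimension less than
$n!$, then $Y$ is rigid with dual $Y'$.
\end{theo}

This is \cite[Theorem 1.1]{Mc}, which is stated for abelian pivotal braided
r-categories with simple unit object. Our categories are of this kind by
\cite[Theorem 2.12]{ALSW}.

The following lemma adapts an argument known for symmetric categories
(cf.\ \cite[Section 4]{CEO} and \cite{EP}).

\begin{lemma}\label{length}
Let $\cC$ be a rigid HLZ category of moderate growth. Then every object $Y$ has
finite length, and $\ell(Y^{\boxtimes n})$ grows at most exponentially.
\end{lemma}

\begin{proof}
By rigidity $\boxtimes$ is exact. Since $V$ is simple, the evaluation of a
nonzero object is surjective, so tensor products of nonzero objects are
nonzero. Let $Z=Y^{\boxtimes n}$ have a filtration with nonzero quotients
$S_1,\dots,S_m$. The $m!$ positive permutation braids preserve the induced
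filtration of $Z^{\boxtimes m}$. On the associated graded object they map
$S_1\boxtimes\cdots\boxtimes S_m$ isomorphically onto distinct summands, so
they are linearly independent. Hence $m!\le C^{nm}$, and $m\le eC^n$.
\end{proof}

\begin{assum}\label{rigid}
From here to the end of Section 6, $\cC$ is a rigid HLZ category of moderate
growth. We do not assume that $V\cong V'$.
\end{assum}

By Lemma \ref{length}, the weights of an object lie in finitely many cosets of
$\Z$ and have real parts bounded below. Also, each intertwining operator
involves only finitely many powers of $\log x$ \cite[Section 3]{HLZ}. The
convergent series below therefore determine their coefficients.

\begin{nota}\label{double}
Boldface denotes doubling: $\db V=V\otimes V$, $\db Y=Y\otimes Y$ for an
object, $\db f=f\otimes f$ for a morphism, and $\db\Y=\Y\otimes\Y$ for an
intertwining operator. We view $\db Y$ both as a $\db V$-module and as an
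object of the Deligne product $\cC\otimes\cC$. The latter is again a locally
finite rigid braided tensor category, with
$\Hom(\db Y,\db Z)=\Hom(Y,Z)^{\otimes2}$ and $\ell(\db Y)=\ell(Y)^2$
\cite[Sections 1.11 and 4.6]{EGNO}.
\end{nota}

The algebra $\db V$ is strongly generated in weights at most $d$, and $\db Y$
is irreducible if $Y$ is \cite[Section 4.7]{FHL}. Formula \eqref{A} remains
true after doubling.

The logarithm-free coefficients of $\Y$ span $X\boxtimes Y$
\cite[Section 4]{HLZ}. The coefficients of $\db\Y$ span a $\db V$-submodule,
which is graded by each of the two operators $L(0)$. Taking bihomogeneous
components, we see that they span all of $(X\boxtimes Y)\otimes(X\boxtimes Y)$.

\section{Orders of vanishing of intertwining operators}

For a series $f$ in complex powers of $x$ and in $\log x$, let $\ord f$ be the
least real part of a power of $x$ occurring in $f$, with $\ord0=\infty$. From
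now on $b$ denotes a constant that may change from line to line. It may depend
on all fixed data, but never on the vector $\theta$ or on its level $N$.

\begin{lemma}\label{modes}
For a module $W$ and homogeneous $v\in V$, we have $v_nW\subset C_1(W)$
whenever $n+1<(\wt v)/d$. The same holds for $\db V$.
\end{lemma}

\begin{proof}
Let $v=a^1_{-n_1}\cdots a^k_{-n_k}\mathbf 1$ with generators $a^i$. Then
$Y(v,x)$ is a multiple of the normally ordered product of the fields
$\partial_x^{n_i-1}Y(a^i,x)$. The regular part of each of these fields maps
into $C_1(W)$. Modulo $C_1(W)$ we are left with the product of the singular
parts, which involves only powers $x^{-j}$ with $j\ge\sum n_i$. Finally,
$\wt v=\sum(\wt a^i+n_i-1)\le d\sum n_i$.
\end{proof}

For an irreducible module $W$, let $\E$ be the nonzero intertwining operator
of type $\binom{V'}{W\;W'}$ given by
\begin{equation}\label{E}
\langle\E(w,x)\theta,v\rangle=
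\langle\theta,\,e^{x^{-1}L(-1)}Y(v,-x^{-1})\,e^{xL(1)}e^{\pi iL(0)}x^{-2L(0)}w\rangle .
\end{equation}
In the notation of \cite[Section 3]{HLZ} this is $A_0(\Omega_0(Y_W))$. It has
no logarithms, and its powers of $x$ lie in one coset of $\Z$. The operator
$\db\E$ is given by the same formula for $\db V$ and $\db W$.

In the next proof, doubling serves to produce vectors killed by $L(1)$. A
tensor cube is used for a related purpose in \cite{L}.

\begin{propo}\label{high}
Let $W$ be irreducible and not $C_1$-cofinite. For infinitely many $N$ there is
a nonzero $\theta_N\in\db W'$ of level $N$, such that for each fixed
$w\in\db W$,
\[
\ord\db\E(w,x)\theta_N\ge\frac N{d-1}-b .
\]
\end{propo}

\begin{proof}
The quotient $Q=W/C_1(W)=\coprod_{k\ge0}Q_k$ is a $\C[L(-1)]$-module, graded by
level, with $Q_0\ne0$. We claim that $Q\otimes Q$ is not finitely generated
under the diagonal action. Otherwise its quotient $Q\otimes(Q/Q_{>0})$, and
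hence $Q$, would be finitely generated. Since $\dim Q=\infty$, we would have
$Q_k\ne0$ for all large $k$. The homogeneous subspaces of $Q\otimes Q$ would
then have unbounded dimensions, which is impossible in a finitely generated
graded $\C[L(-1)]$-module.

Thus the cokernel of $L(-1)$ on $Q\otimes Q$ is infinite dimensional. The
formula $(u\otimes v)_{-1}=\sum_ju_j\otimes v_{-2-j}$ shows that
$C_1(\db W)\subset C_1(W)\otimes W+W\otimes C_1(W)$. So for infinitely many $N$
there is a nonzero $\theta_N\in\db W'$ of level $N$ that annihilates
$C_1(\db W)+L(-1)\db W$.

Let $w$ have level $j$, and let $v\in\db V$ be homogeneous with
$\langle\db\E(w,x)\theta_N,v\rangle\ne0$. By \eqref{E},
$\langle\theta_N,v_n\tilde w\rangle\ne0$ for some $n$ and some $\tilde w$ of
level at most $j$. Lemma \ref{modes} gives
\[
N\le j+\wt v-n-1\le j+(1-1/d)\wt v .
\]
The corresponding power of $x$ is $\wt v-\wt w-\wt\theta_N$, and its real part
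is at least $dN/(d-1)-N-b$.
\end{proof}

In the opposite direction we have the following estimate. It is essential that
the coefficient of $N$ does not depend on $Z$.

\begin{propo}\label{low}
Let $Z$, $M$ and $I$ be objects of $\cC$, with $M$ irreducible, and let
$\mathcal H$ be a finite-dimensional space of $\db V$-intertwining operators
of type $\binom{\db I}{\db Z\;\db M}$. There is a finite-dimensional graded
subspace $Z^0\subset\db Z$ with the following property. For all nonzero
$\mathcal X\in\mathcal H$ and all nonzero $\theta\in\db M$ of level $N$, some
homogeneous $z\in Z^0$ satisfies
\[
\ord\mathcal X(z,x)\theta\le dN+b,
\]
with $b$ independent of $\mathcal X$.
\end{propo}

\begin{proof}
Let $Z^0$ be the sum of the weight spaces whose weights have real part below a
bound, chosen so that $Z^0$ generates $\db Z$. The kernel of
$z\mapsto\mathcal X(z,x)$ is a proper submodule. Choose a homogeneous $z$
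outside it whose weight has least real part. Then $z\in Z^0$. For each
generator $a$ and each $j\ge d$ we have $\mathcal X(a_jz,x)=0$, and therefore
\begin{equation}\label{local}
(y-x)^d\,Y(a,y)\mathcal X(z,x)=(y-x)^d\,\mathcal X(z,x)Y(a,y).
\end{equation}
By \eqref{local}, the kernel of $\mathcal X(z,x)$ is a submodule of $\db M$,
so it is zero.

Let $\theta_0\ne0$ have level $0$. As $\mathcal X$, $z$ and $\theta_0$ vary,
the nonzero series $\mathcal X(z,x)\theta_0$ lie in a fixed finite-dimensional
space. Their orders are therefore bounded by some $b$.

Now let $N>0$. We claim that some weight-lowering mode of a generator does not
kill $\theta$. Filter the monomials in the modes of generators by the sum of
the weights of the generators. The commutator formula and the normal ordering
formula show that interchanging two modes changes the action of a monomial by
terms of lower filtration. So $\db M$ is spanned by monomials applied to
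$\theta$ in which the lowering modes stand on the right. If all lowering modes
killed $\theta$, then $\db M$ would have no vectors of level $0$. This proves
the claim.

Thus for some generator $a$, the coefficient $\theta_1\ne0$ of the lowest power
of $y$ in $Y(a,y)\theta$ has level less than $N$. Apply \eqref{local} to
$\theta$ and extract this power of $y$. The right-hand side gives
$(-x)^d\mathcal X(z,x)\theta_1$, and the left-hand side has order at least
$\ord\mathcal X(z,x)\theta$. Hence
$\ord\mathcal X(z,x)\theta\le d+\ord\mathcal X(z,x)\theta_1$, and we conclude
by induction on $N$.
\end{proof}

\section{Products of intertwining operators}

Fix objects $X$ and $M$, with $M$ irreducible, and an integer $n\ge2$. Put
$T_0=M$, $T_k=X\boxtimes T_{k-1}$ and $T=T_n$. For $\theta\in M$ and
$w=(w_1,\dots,w_n)\in X^n$ we consider the formal series
\[
F(w;x)=\Y(w_1,x_1)\cdots\Y(w_n,x_n)\theta,
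\]
with coefficients in $T$. For $\theta\in\db M$ and $w\in\db X^n$ we define
$\db F(w;x)$ in the same way, using $\db\Y$.

\subsection{A spanning property}

\begin{propo}\label{span}
Let $I$ be an object of $\cC$. There is a finite-dimensional graded subspace
$U\subset X$ with the following property. For all nonzero
$\xi\in\Hom(\db T,\db I)$ and all nonzero $\theta\in\db M$ of level $N$, there
are $w\in(U\otimes U)^n$ and a homogeneous $m\in\db I'$ such that
\[
\langle m,\xi\db F(w;x)\rangle\ne0,\qquad \operatorname{Re}\wt m\le(d+1)N+b,
\]
with $b$ independent of $\xi$.
\end{propo}

\begin{proof}
Put $Z_1=X$ and $Z_k=X\boxtimes Z_{k-1}$. Define isomorphisms
$\alpha_k:T_k\to Z_k\boxtimes M$ by $\alpha_1=1$ and
$\alpha_k=\mathcal A\circ(1\boxtimes\alpha_{k-1})$. Let $\Sigma_k(U,\theta)$ be
the graded subspace of $\db T_k$ spanned by the coefficients of the products
$\db\Y(w_1,x_1)\cdots\db\Y(w_k,x_k)\theta$ with $w_i\in U\otimes U$.

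We claim that for each $z\in\db Z_k$ there is a $U$, independent of $\theta$,
such that the coefficients of $\db\alpha_k^{-1}\db\Y(z,x)\theta$ lie in
$\Sigma_k(U,\theta)$. This is clear for $k=1$. For $k>1$ we may assume that $z$
is a coefficient of $\db\Y(w,x_0)z'$ with $z'\in\db Z_{k-1}$. Choose a $U$ that
works for $z'$ and satisfies $w\in U\otimes U$. A homogeneous functional that
kills $\Sigma_k(U,\theta)$ kills
$\db\Y(w,x_1)\db\alpha_{k-1}^{-1}\db\Y(z',x_2)\theta$. By \eqref{A} it kills
$\db\alpha_k^{-1}\db\Y(\db\Y(w,x_0)z',x_2)\theta$, and so each coefficient of
this series. The claim follows.

The map $\xi\mapsto\xi\db\alpha_n^{-1}\db\Y$ is injective, because the
coefficients of $\db\Y$ span its target. Apply Proposition \ref{low} to the
image of this map, and choose a $U$ that works for all of $Z^0$. For suitable
$z\in Z^0$, the series $\xi\db\alpha_n^{-1}\db\Y(z,x)\theta$ has a nonzero
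coefficient whose weight has real part at most $N+dN+b$. This coefficient lies
in $\xi\Sigma_n(U,\theta)$.
\end{proof}

\subsection{The action of the braid group}

Let $\U\subset(\C^\times)^n$ be the set of points with distinct coordinates,
with a real base point $x_1>\dots>x_n>0$, and let $\widetilde\U$ be its
universal cover. Let $\Omega\subset\U$ be the region $|x_1|>\dots>|x_n|$, and
let $\widetilde\Omega$ be the component over $\Omega$ that contains the base
point.

The group $\mathfrak B$ of deck transformations of $\widetilde\U\to\U/S_n$ is
the braid group of $n$ points in the punctured plane. Let $\sigma_i$ be the
counterclockwise half-turn exchanging $x_i$ and $x_{i+1}$, and let $\tau_j$ be
the counterclockwise turn of $x_j$ around $0$. The $\sigma_i$ and $\tau_n$
generate $\mathfrak B$, and $\tau_j=\sigma_j\tau_{j+1}\sigma_j$. The $\tau_j$
commute with one another, and $\tau_j$ commutes with $\sigma_i$ for
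$j\ne i,i+1$.

The braiding of $\cC$ gives a homomorphism $\rho:\mathfrak B\to\End(T)^\times$.
Here $\rho(\sigma_i)$ is the braiding of the $i$-th and $(i+1)$-st copies of
$X$, and $\rho(\tau_j)$ is the double braiding of the $j$-th copy with
$T_{n-j}$.

Applying \eqref{R} twice gives $\mathcal R^2\Y(w,x)=\Y(w,e^{2\pi i}x)$. So the
formal substitution $x_j\mapsto e^{2\pi i}x_j$ multiplies $F$ by
$\rho(\tau_j)$. Choose $\Lambda_j$, a polynomial in $\rho(\tau_j)$, with
$e^{2\pi i\Lambda_j}=\rho(\tau_j)$, and put $x^\Lambda=\prod_jx_j^{\Lambda_j}$.
Then
\[
F^\circ=x^{-\Lambda}F
\]
involves only integral powers of the variables, and no logarithms.

When $n=2$, the matrix coefficients of $F$ are holomorphic functions on
$\widetilde\U$, and
\begin{equation}\label{exchange}
F(w_1,w_2;\sigma_1x)=\rho(\sigma_1)F(w_2,w_1;x).
\end{equation}
To see this, take $x_0=x_1-x_2$ small and use \eqref{A}. Continuation of the
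iterate along the half-turn gives
\[
\Y(\Y(w_1,e^{\pi i}x_0)w_2,x_1)\theta
=\Y(e^{x_0L(-1)}\Y(w_1,e^{\pi i}x_0)w_2,x_2)\theta
=\Y(\mathcal R\Y(w_2,x_0)w_1,x_2)\theta .
\]
This argument applies with any object in place of $M$.

\subsection{Laurent polynomials}

Put $\Delta=\prod_{i<j}(x_i-x_j)^2$ and $r(x)=\sum_j(|x_j|+|x_j|^{-1})$. A
holomorphic function on $\widetilde\U$ is \emph{tempered} if, on each lift of a
simply connected semialgebraic subset of $\U$, it is bounded by a constant
times a power of $r+|\Delta|^{-1}$.

We use Deligne's existence theorem \cite[Chapter II]{D1}. Every local system
on a smooth complex variety comes from an algebraic vector bundle with regular
connection, and the algebraic sections of this bundle have moderate growth in
flat frames. Since $\U/S_n$ is affine, such a bundle on it is generated by its
global sections. Thus for every finite-dimensional representation of
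$\mathfrak B$ there is a tempered equivariant function on $\widetilde\U$ with
any prescribed value at the base point.

\begin{lemma}\label{AB}
For every $K\ge0$ there are holomorphic functions
$A,B:\widetilde\U\to\End(T)$ and a nonzero symmetric Laurent polynomial $q$
such that
\[
A(\gamma x)=A(x)\rho(\gamma)^{-1},\qquad B(\gamma x)=\rho(\gamma)B(x),\qquad BA=q
\]
for $\gamma\in\mathfrak B$. On each lift of a simply connected semialgebraic
set, $A$ and $B$ are $O(|\Delta|^Kr^b)$ for some $b$.
\end{lemma}

\begin{proof}
Choose tempered functions $A$ and $B_0$ with the two equivariance properties,
both equal to $1$ at the base point. Then $AB_0$ is invariant and tempered, so
it is a regular $\End(T)$-valued function on $\U/S_n$. It is invertible at the
base point. By the Cayley--Hamilton theorem, $AB_0G=q$ for some regular $G$ and
some nonzero regular scalar function $q$. Put $B=B_0G$. Then $BA=q$ wherever
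$q\ne0$, and hence everywhere. Finally, multiply $A$ and $B$ by a high power of
$\Delta$, and change $q$ accordingly.
\end{proof}

The functions $A^\circ=Ax^\Lambda$ and $B^\circ=x^{-\Lambda}B$ on
$\widetilde\Omega$ descend to $\Omega$. We identify them with their Laurent
series; note that $B^\circ A^\circ=q$. In Cauchy's estimate, let the radii of
$x_j,\dots,x_n$ tend to $0$ together, or let all the radii tend to $\infty$.
We find that the exponents $k\in\Z^n$ occurring in $A^\circ$ and $B^\circ$
satisfy
\begin{equation}\label{cone}
k_j+\dots+k_n\ge-b\quad(1\le j\le n),\qquad k_1+\dots+k_n\le b .
\end{equation}

Let the $w_j$ lie in a fixed finite-dimensional graded subspace $U\subset X$,
and let $\theta$ have level $N$. The weights of each $T_j$ have real parts
bounded below. Hence the exponents of $F^\circ$ satisfy
\begin{equation}\label{coneF}
k_j+\dots+k_n\ge-N-b\quad(1\le j\le n).
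\end{equation}
By \eqref{cone} and \eqref{coneF}, the formal product
\[
P(w;x)=A^\circ(x)F^\circ(w;x)=\sum_{k\in\Z^n}P_kx^k
\]
is defined, and $B^\circ P=qF^\circ$.

The next result is a form of generalized rationality. Huang proved such a
property in \cite{H1} for intertwining operator algebras, assuming the
convergence of all products. For $\pi\in S_n$ we write
$x_\pi=(x_{\pi(1)},\dots,x_{\pi(n)})$, and similarly $w_\pi$.

\begin{propo}\label{laurent}
Let $K$ in Lemma \ref{AB} be sufficiently large, depending on $U$. Then:
\begin{enumerate}
\item[(a)] $P(w_\pi;x_\pi)=P(w;x)$ for all $\pi\in S_n$.
\item[(b)] If $P_k\ne0$, then $\sum_{j\in S}k_j\ge-N-b$ for every
$S\subset\{1,\dots,n\}$.
\item[(c)] The weights occurring in $P_k$ have real parts within $b$ of
$N+\sum_jk_j$.
\end{enumerate}
The same statements hold for $\db P=\db A^\circ\db F^\circ$, when
$w\in(U\otimes U)^n$ and $\theta\in\db M$ has level $N$. Moreover,
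$\db B^\circ\db P=q^2\db F^\circ$.
\end{propo}

\begin{proof}
Part (c) holds for $F^\circ$, and it follows for $P$ from \eqref{cone}. The
exponents of $P$ satisfy \eqref{coneF}, so (b) follows from (a). For pure
tensors, $\db P$ is the tensor product of two series $P$, which gives the
doubled statements. It remains to prove (a) when $\pi$ is the transposition of
$i$ and $i+1$.

Let $x^{\Lambda'}$ be the product of the $x_j^{\Lambda_j}$ with $j\ne i,i+1$.
It commutes with $\rho(\sigma_i)$ and $\rho(\tau_{i+1})$. Write
$P=(Ax^{\Lambda'})(x^{-\Lambda'}F)$, and expand both factors in the variables
$x_j$, $j\ne i,i+1$. Call the coefficients $A_\mu$ and $F_\nu(w)$. They depend
on $y=(x_i,x_{i+1})$. Let $\U_2$ be the space $\U$ for two points.

The $A_\mu$ are Cauchy integrals over circles, which are taken large for $j<i$
and small for $j>i+1$. So they are holomorphic on $\widetilde\U_2$. Under
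$\gamma=\sigma_i$ and $\gamma=\tau_{i+1}$ they are multiplied on the right by
$\rho(\gamma)^{-1}$. In sectors near the diagonal they are
$O(|x_i-x_{i+1}|^{K})$.

Each $F_\nu(w)$ is a finite sum of terms obtained from a product
$\Y(w_i,x_i)\Y(w_{i+1},x_{i+1})t$, with $t\in T_{n-i-1}$, by applying modes of
the outer operators and polynomials in the $\rho(\tau_j)$, $j\ne i,i+1$. So its
matrix coefficients are holomorphic on $\widetilde\U_2$. By \eqref{exchange}
and the naturality of $\Y$,
\[
F_\nu(w;\sigma_iy)=\rho(\sigma_i)F_\nu(w_\pi;y),\qquad
F_\nu(w;\tau_{i+1}y)=\rho(\tau_{i+1})F_\nu(w;y).
\]
By \eqref{A}, these matrix coefficients are $O(|x_i-x_{i+1}|^{-K_0})$ in
sectors near the diagonal. Here $K_0$ depends only on the weights of $U$ and of
$X\boxtimes X$. Take $K\ge K_0$.

Fix a homogeneous $m\in T'$ and a monomial in the $x_j$, $j\ne i,i+1$. Let
$G(w;y)$ be the coefficient of this monomial in $\langle m,P(w;x)\rangle$. The
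weight of $m$ bounds the total degree. Together with \eqref{cone} and
\eqref{coneF}, this shows that $G$ is a finite sum of terms
$\langle m,A_\mu F_\nu(w)\rangle$. Hence $G$ is holomorphic on
$\widetilde\U_2$, and
\[
G(w;\sigma_iy)=G(w_\pi;y),\qquad G(w;\tau_{i+1}y)=G(w;y).
\]
The elements $\sigma_i$ and $\tau_{i+1}$ generate the braid group of two points
in $\C^\times$. So $G$ is single valued on $\U_2$, and
$G(w;x_i,x_{i+1})=G(w_\pi;x_{i+1},x_i)$. It is locally bounded near the
diagonal, and so it is holomorphic on $(\C^\times)^2$. It therefore has the
same Laurent expansion for $|x_i|>|x_{i+1}|$ as for $|x_i|<|x_{i+1}|$. This
proves (a).
\end{proof}

\section{The kernels of the contractions}

Let $W$ be an irreducible object and $W^\vee$ its dual. From now on we take
\[
X=W\oplus W^\vee,\qquad M=W' .
\]
Since $\cC$ is braided, $X$ is isomorphic to both of its duals. Let
$e:X\boxtimes M\to V'$ be the nonzero morphism that corresponds to $\E$ on $W$
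and to $0$ on $W^\vee$. Suppressing associativity isomorphisms, put
\[
p=1\boxtimes\cdots\boxtimes1\boxtimes e:\;T_n\longrightarrow
\overline T_n=X^{\boxtimes(n-1)}\boxtimes V',\qquad
p_i=p\,\rho(\sigma_{n-1})\cdots\rho(\sigma_i)
\]
for $1\le i\le n$, so that $p_n=p$. The morphism $p_i$ braids the $i$-th copy
of $X$ past the later copies and contracts it with $M$. For
$S\subset\{1,\dots,n\}$ we define an object of $\cC\otimes\cC$ by
\[
K_{n,S}=\bigcap_{i\in S}\ker\db p_i\subset\db T_n .
\]

The object $T_n$ is a nonzero summand of $(X\oplus M)^{\boxtimes(n+1)}$. By
Lemma \ref{length}, the number
\[
\lambda_0=\limsup_{n\to\infty}\ell(\db T_n)^{1/n}
\]
satisfies $1\le\lambda_0<\infty$.

\begin{propo}\label{upper}
For each $\lambda>\lambda_0$ there is a constant $C$ such that for all $n$ and
$S$,
\[
\ell(K_{n,S})\le C\,\lambda^{n-|S|}(\lambda-\lambda^{-1})^{|S|}.
\]
\end{propo}

\begin{proof}
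For a subquotient $Y$ of any $\db T_n$, put
\[
D(Y)=\sum_{j\ge0}\lambda^{-j}\ell(\db X^{\boxtimes j}\boxtimes Y).
\]
This is finite and additive on short exact sequences. It satisfies
$\ell(Y)\le D(Y)$ and $D(\db X\boxtimes Y)\le\lambda D(Y)$. We prove the stated
bound for $D(K_{n,S})$, with $C=D(\db M)$, by induction on $n$. The case $n=0$
is trivial.

Let $S'=\{i-1: i\in S,\ i\ge2\}$ and $Y=K_{n-1,S'}$. If $1\notin S$, then
$K_{n,S}=\db X\boxtimes Y$ by exactness, so $D(K_{n,S})\le\lambda D(Y)$.

If $1\in S$, then $K_{n,S}$ is the kernel of $\db p_1$ on $\db X\boxtimes Y$.
Let $Q$ be the image. By duality, $e$ corresponds to a nonzero morphism
$\tilde e:M\to X\boxtimes V'$, and this is injective because $M$ is
irreducible. Likewise $p_1$ corresponds to a morphism
$T_{n-1}\to X\boxtimes\overline T_n$. By the naturality of the braiding, this
morphism is $1\boxtimes\tilde e$ followed by a braiding isomorphism. So it is
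injective, and so is its double. The double maps $Y$ into $\db X\boxtimes Q$.
Hence $D(Y)\le\lambda D(Q)$, and
\[
D(K_{n,S})=D(\db X\boxtimes Y)-D(Q)\le(\lambda-\lambda^{-1})D(Y).\qedhere
\]
\end{proof}

\begin{rema}\label{stable}
The kernel of $p$ is stable under every $\rho(\tau_j)$, and hence under every
$\Lambda_j$. For $j<n$ this follows from the naturality of the braiding. For
$j=n$ it holds because $\E(w,e^{2\pi i}x)$ is a fixed scalar multiple of
$\E(w,x)$. Consequently $\ker\db p$ is stable under $\Lambda_j\otimes1$ and
$1\otimes\Lambda_j$.
\end{rema}

\section{The dimension count}

The goal of this section is the following lower bound. Put $s=2d(d+3)$.

\begin{theo}\label{lower}
If $W$ is not $C_1$-cofinite, then for every $n\ge2$,
\[
\max_{|S|\ge n-s}\ell(K_{n,S})\ge e^{-2\sqrt{2sn}}\,\ell(\db T_n).
\]
\end{theo}

\subsection{A lemma on Toeplitz systems}

The next lemma is a variant of Szeg\H{o}'s limit theorem, and we prove it by
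the usual method of traces (cf.\ \cite{GS}). Let $\mathbb T^n$ be the unit
torus, with its Haar probability measure.

\begin{lemma}\label{szego}
Let $H_1$ and $H_2$ be finite-dimensional vector spaces, and let
$\Pi\subset\mathbb R^n$ be bounded and convex. For $\alpha$ in a finite set,
let $\Pi_\alpha\subset\Pi$ be convex and let
$\beta_\alpha:\mathbb T^n\to\Hom(H_1,H_2)$ be bounded and measurable. Suppose
that
\[
\dim\bigcap_{\alpha:\;y\in\Pi_\alpha}\ker\beta_\alpha(x)\le\kappa
\]
for all $y\in\Pi$ and almost all $x$. Let $\mathcal K_N$ be the space of
$H_1$-valued Laurent polynomials $f$ with exponents in $N\Pi$ such that, for
each $\alpha$, the Fourier coefficients of $\beta_\alpha f$ vanish on
$N\Pi_\alpha$. Then
\[
\limsup_{N\to\infty}N^{-n}\dim\mathcal K_N\le\kappa\vol\Pi .
\]
\end{lemma}

\begin{proof}
Choose inner products, and rescale so that
$\sum_\alpha\|\beta_\alpha\|_\infty^2\le1$. For a bounded convex set $\Gamma$,
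put $\Gamma_N=N\Gamma\cap\Z^n$. Let $E_\Gamma$ be the orthogonal projection of
$L^2$ onto the functions with exponents in $\Gamma_N$. Then $\mathcal K_N$ is
the kernel of
\[
G=\sum_\alpha E_\Pi\beta_\alpha^*E_{\Pi_\alpha}\beta_\alpha E_\Pi
\]
on the range of $E_\Pi$. Since $0\le G\le E_\Pi$, we have
$\dim\mathcal K_N\le\tr(E_\Pi-G)^j$ for all $j\ge1$.

For a bounded matrix-valued function $\beta$ with Fourier coefficients
$\beta_l$, the Hilbert--Schmidt norm satisfies
\[
\|[E_\Gamma,\beta]\|_{\rm HS}^2=\sum_{l\in\Z^n}\|\beta_l\|_{\rm HS}^2\;
\#\bigl(\Gamma_N\mathbin{\triangle}(\Gamma_N+l)\bigr)=o(N^n),
\]
by dominated convergence. Also $\|E_\Pi\|^2_{\rm HS}=O(N^n)$. Now expand
$\tr E_\Pi(E_\Pi-G)^j$. By the Cauchy--Schwarz inequality, moving a projection
past a multiplication operator changes each term by $o(N^n)$. Moreover,
$\tr(E_\Gamma\beta)=\#\Gamma_N\int\tr\beta$. It follows that
\[
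\lim_{N\to\infty}N^{-n}\tr(E_\Pi-G)^j=\int_\Pi\int_{\mathbb T^n}
\tr\Bigl(1-\sum_{\alpha:\;y\in\Pi_\alpha}\beta_\alpha(x)^*\beta_\alpha(x)\Bigr)^j
dx\,dy .
\]
As $j\to\infty$, the integrand decreases to the dimension of the common kernel.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

Fix $n$. The subquotients of finite direct sums of copies of
$T_n\oplus\overline T_n$ form a category equivalent to the category of
finite-dimensional modules for a finite-dimensional algebra
\cite[Section 2]{D2}. Let $I$ be the direct sum of the injective hulls, in this
category, of its irreducible objects. Then $\db I$ has the same description in
the Deligne square of this category. There the functor
\[
\Phi(Y)=\Hom(Y,\db I)^*
\]
is exact, and $\dim\Phi(Y)=\ell(Y)$. Put $H_1=\Phi(\db T_n)$,
$H_2=\Phi(\overline{\db T}_n)$ and $R=\dim H_1=\ell(\db T_n)$. We use the same
letter for a morphism and for its image under $\Phi$. Thus
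\begin{equation}\label{dimker}
\dim\bigcap_{i\in S}\ker(\db p_i:H_1\to H_2)=\ell(K_{n,S}).
\end{equation}

A vector $m\in\db I'$ defines a linear map $m_*:\db T_n\to H_1$ by
$m_*(t)(\xi)=\langle m,\xi t\rangle$, and similarly a map
$\overline{\db T}_n\to H_2$. These maps commute with $\End(T)^{\otimes2}$ and
with $\db p$.

Let $U_0$ be the subspace given by Proposition \ref{span}, and put
$U=\sum_{j\le R}L(-1)^jU_0$. Choose $A$, $B$ and $q$ so that Proposition
\ref{laurent} holds for $U$. None of these choices depends on $N$. Now take
$\theta=\theta_N$ as in Proposition \ref{high}, with $N$ large. We consider
only homogeneous $m$ satisfying the weight bound of Proposition \ref{span}. For
$w\in(U\otimes U)^n$ put
\[
P_{m,w}=m_*\db P(w;x).
\]

\paragraph{The exponents.}
Let $k$ be an exponent occurring in $P_{m,w}$. By Proposition
\ref{laurent}(c), $\sum k_j\le dN+b$. By Proposition \ref{laurent}(b), the sum
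of the negative $k_j$ is at least $-N-b$. So for large $N$, the series
$P_{m,w}$ is an $H_1$-valued Laurent polynomial whose exponents satisfy
\begin{equation}\label{ball}
|k_1|+\dots+|k_n|\le(d+3)N .
\end{equation}

\paragraph{The rank.}
We claim that $R$ of the $P_{m,w}$ are linearly independent over
$\C[x_1,\dots,x_n]$. The series $q^2m_*\db F(w;x)=\db BP_{m,w}$ converges on
$\widetilde\Omega$. So we may identify $m_*\db F(w;x)$ with a meromorphic
function there, compatibly with differentiation.

Let $\mathcal S_j$ be the span, over the field of meromorphic functions, of
the partial derivatives of order at most $j$ of the functions $m_*\db F(w;x)$
with $w\in(U_0\otimes U_0)^n$. This chain is constant from its first repetition
on, so $\mathcal S_R$ is stable under differentiation. Its basis in reduced row
echelon form is therefore constant. If $\dim\mathcal S_R<R$, some nonzero
$\xi\in H_1^*=\Hom(\db T_n,\db I)$ would annihilate $\mathcal S_R$, contrary to
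Proposition \ref{span}. Hence $\dim\mathcal S_R=R$.

By the $L(-1)$-derivative property, $\mathcal S_R$ is spanned by functions
$m_*\db F(w;x)=q^{-2}\db BP_{m,w}$ with $w\in(U\otimes U)^n$. This proves the
claim. Fix such independent polynomials $P^1,\dots,P^R$.

\paragraph{The vanishing conditions.}
In the product $\db p\db F(w;x)$, the innermost factor is
$\db\E(\bar w_n,x_n)\theta_N$, where $\bar w_n$ is the component of $w_n$ in
$\db W$. By Proposition \ref{high}, the terms of $\db F$ in which the power of
$x_n$ has real part less than $N/(d-1)-b$ lie in $\ker\db p$. By Remark
\ref{stable}, the same is true of $q^2\db F^\circ=\db B^\circ\db P$, with a
larger $b$. Thus for large $N$, the series $\db p\db B^\circ\db P$ has no terms
with $k_n<N/d$.

Apply this to $w_\pi$ and $x_\pi$, and use Proposition \ref{laurent}(a). We
obtain, for every $\pi\in S_n$,
\begin{equation}\label{vanish}
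\db p\db B^\circ(x_\pi)P_{m,w}(x)\quad\text{has no terms with }k_{\pi(n)}<N/d .
\end{equation}

The function $B^\circ$ is bounded on the part of $\Omega$ near $\mathbb T^n$,
and it extends continuously to $\mathbb T^n\cap\U$. By dominated convergence,
its Laurent coefficients are the Fourier coefficients of its boundary value.
Define
\[
\beta_\pi(x)=\db p\db B^\circ(x_\pi):H_1\to H_2\qquad(x\in\mathbb T^n\cap\U),
\]
\[
\Pi=\Bigl[0,\frac1{2d}\Bigr]^n+\Bigl\{y:\sum|y_j|\le d+3\Bigr\},\qquad
\Pi_\pi=\Bigl\{y\in\Pi:y_{\pi(n)}<\frac1d\Bigr\}.
\]
Let $\mathcal K_N$ be the corresponding space in Lemma \ref{szego}. By
\eqref{ball} and \eqref{vanish}, it contains the linearly independent
polynomials $x^lP^j$, for $1\le j\le R$ and $l\in\Z^n\cap[0,N/2d]^n$. Hence
\begin{equation}\label{many}
\dim\mathcal K_N\ge R\,(N/2d)^n\qquad\text{for infinitely many }N .
\end{equation}

\paragraph{The common kernel of the symbols.}
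For distinct $\varphi_1,\dots,\varphi_n\in(0,2\pi)$, let
$[\varphi_1,\dots,\varphi_n]\in\widetilde\U$ be the limit of the points of
$\widetilde\Omega$ with $\arg x_j=\varphi_j$ as all $|x_j|\to1$. Suppose that
$\varphi_i>\varphi_{i+1}$. Starting from the base point, rotate the $x_j$ to
these arguments, exchange the radii of $x_i$ and $x_{i+1}$, and rotate back.
This path is homotopic to the counterclockwise half-turn. Therefore
\[
[\dots,\varphi_i,\varphi_{i+1},\dots]=\sigma_i[\dots,\varphi_{i+1},\varphi_i,\dots].
\]
Now let $\varphi_1<\dots<\varphi_n$ and $\tilde x=[\varphi_1,\dots,\varphi_n]$.
Repeated use of the last formula gives
\[
[\varphi_1,\dots,\varphi_{i-1},\varphi_{i+1},\dots,\varphi_n,\varphi_i]
=\sigma_{n-1}\cdots\sigma_i\,\tilde x .
\]
Let $x\in\mathbb T^n$ be the point with arguments $\varphi_j$, and let $\pi$ be
the permutation that moves $i$ to the last place and keeps the order of the
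other indices. By Remark \ref{stable}, the factor $x^{-\Lambda}$ in $B^\circ$
does not affect the kernel of $\beta_\pi$. The equivariance of $B$ thus gives
\[
\ker\beta_\pi(x)=\ker\bigl(\db p\db B(\sigma_{n-1}\cdots\sigma_i\tilde x)\bigr)
=\ker\bigl(\db p_i\db B(\tilde x)\bigr).
\]
The operator $\db B(\tilde x)$ is invertible when $q(x)\ne0$.

For $y\in\Pi$, at most $s=2d(d+3)$ coordinates satisfy $y_i\ge1/d$. Almost
every point of $\mathbb T^n$ has the form above after a permutation of the
coordinates, and such a permutation merely permutes the pairs
$(\beta_\pi,\Pi_\pi)$. By \eqref{dimker}, the hypothesis of Lemma \ref{szego}
therefore holds with
\[
\kappa=\max_{|S|\ge n-s}\ell(K_{n,S}).
\]

\paragraph{The volume.}
Decompose $\Pi$ according to the set of coordinates that lie outside
$[0,1/2d]$. This gives
\[
\vol\Pi=\sum_{j=0}^n\binom nj(2d)^{j-n}\frac{(2(d+3))^j}{j!}
\le(2d)^{-n}\sum_{j\ge0}\frac{(2sn)^j}{(j!)^2}\le(2d)^{-n}e^{2\sqrt{2sn}} .
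\]
Lemma \ref{szego} and \eqref{many} now yield $R\le\kappa\,e^{2\sqrt{2sn}}$.
This proves Theorem \ref{lower}.\qed

\section{The braided tensor category structure}

We now keep only Assumption \ref{assum}.

\begin{theo}\label{cofinite}
Every object of a rigid HLZ category of moderate growth is $C_1$-cofinite.
\end{theo}

\begin{proof}
Objects have finite length by Lemma \ref{length}, and the functor
$W\mapsto W/C_1(W)$ is right exact. So it suffices to treat an irreducible
object $W$. Suppose that $W$ is not $C_1$-cofinite. Choose $\lambda>\lambda_0$
with $\lambda-\lambda^{-1}<\lambda_0$. For $n\ge s$, Theorem \ref{lower} and
Proposition \ref{upper} give
\[
\ell(\db T_n)\le C\,e^{2\sqrt{2sn}}\,\lambda^s(\lambda-\lambda^{-1})^{n-s}.
\]
Taking $n$-th roots, we obtain $\lambda_0\le\lambda-\lambda^{-1}$, a
contradiction.
\end{proof}

\begin{propo}\label{monoidal}
For a rigid HLZ category $\cC$ of moderate growth, the inclusion
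$\cC\subset\cC_1(V)$ is a braided monoidal functor.
\end{propo}

\begin{proof}
For objects $X$ and $Y$ of $\cC$, the universal property of $\hb$ gives a
surjection $\mu:X\hb Y\to X\boxtimes Y$ that carries one canonical intertwining
operator to the other. Both structures are described by Definition
\ref{hlz}(c). So the maps $\mu$ are compatible with the unit, associativity and
braiding isomorphisms, which we suppress. We have to show that $\mu$ is
injective.

Let $\mathrm{ev}:X^\vee\boxtimes X\to V$ and
$\mathrm{coev}:V\to X\boxtimes X^\vee$ be duality morphisms in $\cC$, and put
\[
g=1_X\hb(\mathrm{ev}\circ\mu)\hb1_Y:\;(X\hb X^\vee)\hb(X\hb Y)\longrightarrow X\hb Y .
\]
We can write $g=g_1\hb1_Y=1_X\hb g_2$, with $g_1:(X\hb X^\vee)\hb X\to X$ and
$g_2:X^\vee\hb(X\hb Y)\to Y$. Each $g_i$ factors through the corresponding
triple tensor product in $\cC$. In particular $g_1=\bar g_1\circ(\mu\hb1)$, and
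the rigidity axiom in $\cC$ says that $\bar g_1\circ(\mathrm{coev}\hb1_X)=1_X$.

Thus $g$ factors through both $\mu\hb1$ and $1\hb\mu$. The intertwining
operator associated with $g$ therefore vanishes when either of its arguments
lies in $\ker\mu$. So $g=\bar g\circ(\mu\hb\mu)$ for some $\bar g$. Since
$\mu\hb1$ is surjective, $\bar g\circ(1\hb\mu)=\bar g_1\hb1_Y$. Hence
\[
\bar g\circ(\mathrm{coev}\hb1)\circ\mu
=(\bar g_1\hb1_Y)\circ(\mathrm{coev}\hb1_X\hb1_Y)=1_{X\hb Y},
\]
and $\mu$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). If $V\cong V'$, then $\cC$ is rigid by Theorem \ref{mcrae}.
Whenever $\cC$ is rigid, Theorem \ref{cofinite} and Proposition \ref{monoidal}
give (ii) and the assertion about the inclusion.

Assume (ii), with $V\cong V'$. By Theorem \ref{huang}, $\cC$ is an HLZ
category. A nonzero morphism $Z\to V$ is surjective, so it induces a nonzero
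map $Z/C_1(Z)\to V/C_1(V)=\C$. Hence $\dim\Hom(Z,V)\le\dim Z/C_1(Z)$. Nahm's
inequality then gives
\[
\dim\Hom\bigl((Y')^{\boxtimes n}\boxtimes Y^{\boxtimes n},V\bigr)
\le\bigl(\dim Y'/C_1(Y')\cdot\dim Y/C_1(Y)\bigr)^n .
\]
By Theorem \ref{mcrae}, $Y$ is rigid with dual $Y'$; this is McRae's argument
for rigidity in \cite{Mc}. The left-hand side therefore equals
$\dim\End(Y^{\boxtimes n})$, and $\cC$ has moderate growth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $\cC$ be an HLZ category whose objects have finite length, with finitely
many irreducible objects. Let $C$ be the largest length of a tensor product of
two irreducible objects. The universal property makes $\boxtimes$ right exact,
so $\ell(Y\boxtimes Z)\le C\ell(Y)\ell(Z)$. Since $\dim\End(Z)\le\ell(Z)^2$,
the category has moderate growth. The first assertion now follows from Theorem
\ref{main}.

A rational $V$ has finitely many irreducible admissible modules, and they are
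all ordinary \cite{DLM}. If their finite direct sums form an HLZ category, then
they are $C_1$-cofinite by the first assertion. By \cite[Theorem A]{L}, a
strongly finitely generated rational vertex operator algebra of CFT type with
this property is $C_2$-cofinite. Conversely, the modules for a $C_2$-cofinite
vertex operator algebra of CFT type form an HLZ category by \cite{H3}.
\end{proof}

\begin{thebibliography}{CJORY}

\bibitem[ALSW]{ALSW} R. Allen, S. Lentner, C. Schweigert and S. Wood, Duality
structures for module categories of vertex operator algebras and the Feigin
Fuchs boson, arXiv:2107.05718.

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof and V. Ostrik, On Frobenius exact
symmetric tensor categories, \emph{Ann. of Math.} {\bf 197} (2023), 1235--1279.

\bibitem[CJORY]{CJORY} T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout and
J. Yang, Tensor categories arising from the Virasoro algebra, \emph{Adv. Math.}
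{\bf 380} (2021), 107601.

\bibitem[D1]{D1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points
singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[D2]{D2} P. Deligne, Cat\'egories tannakiennes, in: \emph{The
Grothendieck Festschrift}, Vol. II, Birkh\"auser, 1990, 111--195.

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Twisted representations of
vertex operator algebras, \emph{Math. Ann.} {\bf 310} (1998), 571--600.

\bibitem[DRXZ]{DRXZ} C. Dong, L. Ren, F. Xu and Y. Zhu, The equivalence of
rationality and $C_2$-cofiniteness for unitary vertex operator algebras,
arXiv:2612.44915.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik,
\emph{Tensor Categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects
of moderate growth in semisimple braided categories, arXiv:2412.17681.

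\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic
approaches to vertex operator algebras and modules, \emph{Mem. Amer. Math.
Soc.} {\bf 104} (1993), no. 494.

\bibitem[GS]{GS} U. Grenander and G. Szeg\H{o}, \emph{Toeplitz Forms and Their
Applications}, University of California Press, 1958.

\bibitem[H1]{H1} Y.-Z. Huang, Generalized rationality and a ``Jacobi identity''
for intertwining operator algebras, \emph{Selecta Math.} {\bf 6} (2000),
225--267.

\bibitem[H2]{H2} Y.-Z. Huang, Differential equations and intertwining
operators, \emph{Commun. Contemp. Math.} {\bf 7} (2005), 375--400.

\bibitem[H3]{H3} Y.-Z. Huang, Cofiniteness conditions, projective covers and
the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra} {\bf 213}
(2009), 458--475.

\bibitem[H4]{H4} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor categories,
arXiv:2509.20737.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor
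product theory for generalized modules for a conformal vertex algebra,
arXiv:0710.2687.

\bibitem[L]{L} J. Liu, Rational vertex operator algebras with $C_1$-cofinite
modules, arXiv:2612.33254.

\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of
moderate growth and applications to vertex operator algebras,
arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products of vertex
operator algebras, arXiv:1305.3008.

\bibitem[N]{N} W. Nahm, Quasi-rational fusion products, \emph{Internat. J.
Modern Phys. B} {\bf 8} (1994), 3693--3702.

\end{thebibliography}

\end{document}
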